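\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\tO}{\widetilde O}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\DN}{DN}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Dirichlet-to-Neumann isospectral deformations]{Spectral invariants and
isospectral deformations of Dirichlet-to-Neumann operators}
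\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We refine the eigenvalue expansion of Lagac\'e and St-Amant for the
Dirichlet-to-Neumann map $\DN_\lambda$ on a surface into a quantisation rule
with local coefficients. For planar domains we find the leading term of every
coefficient. It follows that, for a single $\lambda\ne0$, the spectrum
determines the disk, and isospectral families of planar domains are precompact
in $C^\infty$. We then show that the spectrum does not determine the domain, even
locally. For every real $\lambda$ there is an infinite-dimensional family of
pairwise non-congruent, smooth, strictly convex planar domains on which
$\DN_\lambda$ has the same spectrum. This includes the Steklov problem.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Dirichlet-to-Neumann map}

Consider a compact Riemannian surface $\Omega$ with smooth boundary $\Sigma$, a
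real potential $\tau\in C^\infty(\Omega)$, and $\lambda\in\R$ such that the
Dirichlet problem for $\Delta+\lambda\tau$ is uniquely solvable. The operator
$\DN_\lambda$ sends $f$ to the outward normal derivative $\del_\nu U$, where
\[
(\Delta+\lambda\tau)U=0\ \text{ in }\Omega,\qquad U=f\ \text{ on }\Sigma .
\]
We write $\sigma_0\le\sigma_1\le\dots$ for its eigenvalues. The case $\lambda=0$
is the Steklov problem. For domains in the plane or in another space form we
always take $\tau\equiv1$; see \cite{GLP} for a survey of the Euclidean case.

\subsection{Spectral asymptotics}

For $\lambda=0$ the eigenvalues depend, up to $O(j^{-\infty})$, only on the
lengths of the boundary components. This is due to Rozenblum \cite{Roz} and
Guillemin--Melrose (see \cite{Edw}) for simply connected surfaces, and to
Girouard, Parnovski, Polterovich and Sher \cite{GPPS} in general.

Lagac\'e and St-Amant \cite[Theorems 1.2 and 1.3]{LS} treated all $\lambda$. To a
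boundary component of length $2\pi L$ they attach a series
\[
\xi_j\sim\frac jL+\sum_{n\ge1}s_nj^{-n}
\]
which depends only on a collar of that component. They prove that the spectrum
is, to all orders, the union of these sequences, each counted twice. They show
that $s_n$ is a polynomial in $\lambda$ of degree at most $n$, and compute $s_1$
and $s_2$.

Our first result describes all the coefficients. Near the component, choose
coordinates $(s,t)$, $t\ge0$, in which the metric is
$e^{2\omega}(ds^2+dt^2)+O(t^\infty)$ with $\omega(s,0)=0$, and put
$G=\tau e^{2\omega}$. Let $\kappa$ be the geodesic curvature, $K_g$ the Gaussian
curvature, and $\av$ the average over the component.

\begin{thm}\label{thm:rule}
The series $\xi_j$ is the formal solution of
\begin{equation}\label{eq:rule}
\xi_j+\sum_{n\ge1}c_n\xi_j^{-n}=\frac jL ,
\end{equation}
where the coefficients have the following properties.
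\begin{enumerate}
\item[(A)] Give $\lambda\,\del_s^a\del_t^bG(s,0)$ the weight $a+b+2$. Then $c_n$
is the average of a universal polynomial of weight $n+1$ in these functions, and
\[
c_n=2^{-n}\lambda\av\del_t^{n-1}G+O(\lambda^2).
\]
In particular, $c_n$ and $s_n$ have degree at most $\lceil n/2\rceil$ in $\lambda$.
\item[(B)] If $\tau\equiv1$, then
\[
c_1=\frac\lambda2,\qquad c_2=-\frac\lambda2\av\kappa,\qquad
c_3=\frac\lambda4\av(2\kappa^2-K_g)-\frac{\lambda^2}8 .
\]
\item[(C)] For a planar domain and every $m\ge1$,
\begin{align*}
c_{2m+3}&=\tfrac12\lambda\av\big((\kappa^{(m)})^2+\dots\big),\\
c_{2m+4}&=-\tfrac12(2m+3)\lambda\av\big(\kappa(\kappa^{(m)})^2+\dots\big),
\end{align*}
where the dots stand for polynomials in $\lambda,\kappa,\dots,\kappa^{(m-1)}$.
\end{enumerate}
\end{thm}

\subsection{Inverse spectral geometry}

By \cite[Theorem 1.5]{LS}, for $\lambda\neq0$ the spectrum determines the number
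of boundary components and, for each of them, $L$ and all the $s_n$. It therefore
determines the $c_n$. When $\tau\equiv1$, the quantities extracted from the $s_n$
in \cite{LS} are $\lambda$ and $\int\kappa\,ds$. Theorem \ref{thm:rule} gives much more.

\begin{cor}
Let $\lambda\ne0$. A geodesic disk in $\R^2$, $\mathbb S^2$ or $\mathbb H^2$ is
determined by the spectrum of $\DN_\lambda$ among the smooth bounded domains of the
same space.
\end{cor}

\begin{proof}
An isospectral domain has connected boundary, and $c_2,c_3$ give the mean and the
variance of $\kappa$. Its boundary thus has the same constant curvature as that
of the disk.
\end{proof}

\begin{thm}\label{thm:compact}
Let $\lambda\neq0$. On a family of smooth bounded planar domains with the same
$\DN_\lambda$ spectrum, $\kappa$ and each of its derivatives are uniformly
bounded, and the rolling radius is bounded below. Hence every sequence in the
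family has a subsequence which converges in $C^\infty$, up to diffeomorphisms, to
a compact flat surface with boundary.
\end{thm}

The corresponding theorem for the Dirichlet Laplacian is due to Melrose \cite{Mel}
and to Osgood, Phillips and Sarnak \cite{OPS}. For $\lambda=0$ all the $c_n$ vanish.
Compactness was proved in that case, with global invariants, by Jollivet and
Sharafutdinov \cite{JS} for simply connected domains and by Jin and Wang
\cite{JW1,JW2} in general.

The natural next question is whether the spectrum determines a planar domain, at
least up to finitely many possibilities. Gordon, Herbrich and Webb \cite{GHW} found
isospectral flat surfaces by Sunada's method. Hu, Shi and Tang \cite{HST} recently
constructed pairs of Steklov isospectral, strictly convex, real-analytic planar
domains. Their proof uses conformal invariance, which is lost when
$\lambda\ne0$. Grebenkov, Levitin and Polterovich \cite[\S2.5]{GLP} record as open
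the existence of non-isometric $\DN_\lambda$-isospectral Euclidean domains. Our
main theorem provides them for every $\lambda$, and in continuous families.

\begin{thm}\label{thm:main}
For every $\lambda\in\R$ there is a family of bounded, strictly convex planar
domains with $C^\infty$ boundary, smoothly parametrised by the open unit ball of
$\ell^2$, with the following properties.
\begin{enumerate}
\item No two of the domains are congruent.
\item The operator $\DN_\lambda$ is defined on each of them, and its spectrum,
with multiplicities, is the same for all of them.
\end{enumerate}
\end{thm}

To our knowledge, no non-trivial isospectral deformation of a planar domain was
known even for $\lambda=0$. Our families depend on $\lambda$, and their boundaries
are not real-analytic. We do not know whether analytic deformations exist.

\subsection{Sketch of the proof of Theorem \ref{thm:main}}

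Consider a curve of length $2\pi$ with curvature $1+h$, where the Fourier
coefficients of $h$ decay only slightly faster than every power. The eigenvalues
come in pairs, and we compute their asymptotics beyond all orders of
\eqref{eq:rule}. The width of the $j$th pair is about $|\hat h_{2j}|$. Its centre
involves a discrete Hilbert transform of the sequence $|\hat h_n|^2$. To leading
order the phases of the $\hat h_n$ are invisible, much as they are for Hill's
equation \cite{MT}.

We therefore move some phases and repair the spectrum with the remaining
freedom. The even moduli correct the widths. The odd moduli correct the
oscillating part of the centres. For their slowly varying part, we concentrate the
high frequencies of $h$ at two points and shift mass from one to the other. This
acts through the non-local part of $\DN_\lambda$. Finally, Theorem
\ref{thm:rule}(C) lets us correct each $c_n$ at its own frequency scale. The
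resulting map is a compact perturbation of the identity, so only finitely many
equations are left for infinitely many free phases.

\subsection{Plan of the paper}

Theorems \ref{thm:rule} and \ref{thm:compact} are proved in Sections
\ref{sec:rule} and \ref{sec:compact}. Section \ref{sec:disk} studies the operator
near the disk. Section \ref{sec:beyond} contains the refined asymptotics, and Section
\ref{sec:deform} the construction of the isospectral families.

\subsection{Notation}

On $\R/2\pi\Z$ we write $e_n=e^{ins}$, $\br{f,g}=\av f\bar g$,
$\hat f_n=\br{f,e_n}$ and $D=-i\del_s$. The primitive with mean zero is
$\del^{-1}$, and $\br n=1+|n|$. We fix a smooth even cutoff $\chi$, equal to $1$ on
$[-1,1]$ and supported in $[-2,2]$.

\section{The quantisation rule}\label{sec:rule}

To obtain the coordinates $(s,t)$, take an isothermal coordinate $z$ on a collar,
and let $z=\gamma(s)$ be the boundary, parametrised by arc length with $\Omega$ on the
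left. Then choose $z(s,t)$ with Taylor series $\sum_l\gamma^{(l)}(s)(it)^l/l!$.
We have $\del_t\omega=-\kappa$ and $\del_t^2\omega=-K_g$ at $t=0$. For a planar
domain, as Taylor series in $t$,
\begin{equation}\label{eq:G}
G=|\gamma'(s+it)|^2=\exp\Big(-2\,\frac{\sinh tD}{D}\,\kappa\Big).
\end{equation}

\begin{lem}\label{lem:wkb}
There are unique formal series
\[
p=\sigma+\sum_{n\ge1}p_n(s)\sigma^{-n},\qquad A=1+\sum_{n\ge2}A_n(s,y)\sigma^{-n},
\]
with $A_n$ a polynomial in $y$ divisible by $y^2$, such that
\[
U=\exp\Big(i\int_0^sp-\sigma t\Big)A(s,\sigma t)
\]
formally solves $(\del_s^2+\del_t^2+\lambda G)U=0$. The function $p_n$ is a universal
polynomial of weight $n+1$, the coefficients of $A_n$ have weight $n$, and
$c_n:=\av p_n$ is real.
\end{lem}

\begin{proof}
The equation reads
\begin{equation}\label{eq:transport}
\sigma^2(A_{yy}-2A_y)+(\sigma^2-p^2+ip')A+2ipA_s+A_{ss}+\lambda G(s,y/\sigma)A=0.
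\end{equation}
The coefficient of $\sigma^{2-n}$ gives
$\del_y^2A_n-2\del_yA_n-2p_{n-1}=R_n$, where $R_n$ is a polynomial in $y$ of weight
$n$ determined by the previous steps. If $Q$ is the unique polynomial with
$\del_yQ-2Q=R_n$, the solution is $p_{n-1}=Q(0)$, $\del_yA_n=Q-Q(0)$.

Since $-\del_tU=\sigma U$ at $t=0$, the divergence-free field $\im(\bar U\nabla U)$
is tangent to the boundary. Hence $\int_0^\infty\im(\bar U\del_sU)\,dt$, computed
term by term, is independent of $s$. It equals $\exp(-2\int_0^s\im p)$ times a
periodic series with leading term $1/2$. Thus $\av\im p=0$.
\end{proof}

For $\tau\equiv1$ the first two steps give $p_1=\lambda/2$ and
$p_2=-\lambda\kappa/2$.

\begin{proof}[Proof of Theorem \ref{thm:rule}]
By \cite[Theorem 1.3]{LS} we may assume that $\Omega$ is simply connected.
Truncate $p$ after $p_M$ and $A$ after $A_{M+1}$. Choose $\sigma$ near $j/L$ with
$\av p=j/L$, so that $U$ is periodic in $s$, and cut $U$ off away from $\Sigma$.
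Then $\del_\nu U=\sigma U$ and $(\Delta+\lambda\tau)U=O(j^{-M})$. By elliptic
estimates, $u=U|_\Sigma$ satisfies $\|(\DN_\lambda-\sigma)u\|_{L^2}=O(j^{-M})$. The
same holds for $\bar u$, which is asymptotically orthogonal to $u$. So there are two
eigenvalues within $O(j^{-M})$ of $\sigma$. By \cite[Theorem 1.2]{LS} they are
$\sigma_{2j-1}$ and $\sigma_{2j}$. This proves \eqref{eq:rule}.

Take the part of \eqref{eq:transport} which is linear in $\lambda$, average it in
$s$, and integrate it against $e^{-2y}dy$. The terms containing the $A_n$
disappear, and we obtain
\begin{equation}\label{eq:laplace}
\sum_nc_n\sigma^{-n}=\lambda\int_0^\infty e^{-2\sigma t}\av G(\cdot,t)\,dt+O(\lambda^2)
\end{equation}
as formal series. This is the formula in (A). Each factor $\lambda$ carries weight
at least $2$, and inverting \eqref{eq:rule} preserves weights. The bound on the
degrees follows.

If $\tau\equiv1$, then $\del_t^2G=4\kappa^2-2K_g$ on $\Sigma$. The only non-linear
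monomial of weight $4$ is $(\lambda G)^2$. Its coefficient is $-1/8$, because
$p=\sqrt{\sigma^2+\lambda}$ when $G\equiv1$. This proves (B).

In the planar case, \eqref{eq:G} shows that $p_n/\lambda$ is a polynomial of weight
$n-1$ in $\lambda$ and the $\kappa^{(l)}$, which have weights $2$ and $l+1$. Call a
monomial \emph{reduced} if it contains no derivative, or if its highest
derivative occurs at least twice. After integrating by parts, we may assume that all
monomials in $c_n$ are reduced. Counting weights gives (C), apart from the two
numerical coefficients.

To find them, take $\kappa=\kappa_0+\eps f$ with $\kappa_0$ constant and $\av f=0$.
The coefficient of $\eps^2$ in the integral in \eqref{eq:laplace} is
\[
\sum_{n\ne0}|\hat f_n|^2\int_0^\infty e^{-2(\sigma+\kappa_0)t}\,\frac{\cosh2nt-1}{n^2}\,dt
=\frac12\sum_{m\ge0}\frac{\av(f^{(m)})^2}{(\sigma+\kappa_0)^{2m+3}} .
\]
The terms of order $0$ and $1$ in $\kappa_0$ give $1/2$ and $-(2m+3)/2$. The other
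reduced cubic monomials with $2m$ derivatives do not contribute, since all their
factors are differentiated.
\end{proof}

\section{Compactness of isospectral families}\label{sec:compact}

The first part of the proof follows Melrose \cite{Mel}. The second reflects the
presence of continuous Steklov spectrum at a quadratic cusp \cite{NT}.

\begin{proof}[Proof of Theorem \ref{thm:compact}]
The lengths and the $c_n$ are fixed, so $c_3$ bounds $\kappa$ in $L^2$. Suppose that
$\kappa$ is bounded in $H^{m-1}$, and put $f=\kappa^{(m-1)}$. By its weight, each
monomial hidden in the dots in $c_{2m+3}$ is a bounded function times $f^l$ with
$l\le4$. As $\|f\|_\infty^2\le C\|f\|_{L^2}\|f\|_{H^1}$, we get
$\|f'\|_{L^2}^2\le C(1+\|f'\|_{L^2})$. So $\kappa$ is bounded in every $H^m$.

The rolling radius $\rho$ is the width of the largest embedded interior normal
collar. If $\rho<1/\sup|\kappa|$, there is a chord of $\Omega$ of length $2\rho$
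which is normal to $\Sigma$ at both ends. Place it on the $y$-axis. The boundary arcs
through its ends are disjoint graphs $y=f_\pm(x)$ over a fixed interval
$|x|\le x_0$, and $0<f_+-f_-\le2\rho+Cx^2$.

Fix $0\ne\psi\in C_c^\infty(1,2)$. For dyadic $\delta\in[\sqrt\rho,x_0/2]$, let
$U_\delta$ equal $\psi(x/\delta)$ on the part of $\Omega$ between the graphs, and
zero elsewhere. These functions lie in $H^1(\Omega)$, have disjoint supports, and
satisfy $\|U_\delta\|^2_{H^1}\le C\delta$ and $\int_\Sigma U_\delta^2\ge\delta/C$.
Hence, for some fixed $b$, the form
\[
\int_\Omega(|\nabla U|^2-\lambda U^2)-b\int_\Sigma U^2
\]
has negative index at least $\frac12\log_2(1/\rho)-C$. Splitting $H^1(\Omega)$ into
$H^1_0(\Omega)$ and the solutions of the Helmholtz equation, as in \cite{Fri}, shows
that this index is $\#\{j:\sigma_j<b\}$ plus the number of Dirichlet eigenvalues
below $\lambda$. The first number is fixed. The second is at most
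$C|\lambda|\operatorname{area}(\Omega)$ by \cite{LY}, and the area is bounded in
terms of the perimeter. Thus $\rho\ge\rho_0>0$.

The curves parallel to $\Sigma$ at distance $\rho_0/2$ have two-sided collars of
fixed width, and all their derivatives are bounded. After translations, a
subsequence of the domains that they bound converges in $C^\infty$ to a smooth
planar domain. The collars along $\Sigma$ converge as well, which finishes the proof.
\end{proof}

\section{The Dirichlet-to-Neumann map near the disk}\label{sec:disk}

Since $\DN_\lambda(R\Omega)=R^{-1}\DN_{\lambda R^2}(\Omega)$, it suffices to prove
Theorem \ref{thm:main} for small $|\lambda|$.

For a small function $h$ of mean zero, possibly complex-valued, put
\[
\kappa=1+h,\qquad a=\del^{-1}h,\qquad\phi=s+a .
\]
Call $h$ \emph{closed} if $\av e^{\pm i\phi}=0$. A small real closed $h$ defines a
strictly convex curve $\gamma$ by $\gamma'=e^{i\phi}$. By the implicit function theorem,
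every small $h$ is made closed by adding a unique small combination of $e_1$ and
$e_{-1}$. We denote the result, which is holomorphic in $h$, by $h^\natural$.

\subsection{Structure of the operator}

An operator has \emph{order} $m$ if it is bounded from $H^l$ to $H^{l-m}$,
uniformly in the parameters, for $l$ in a fixed large interval. We measure $h$ in
$C^r$, where $r\ge10$ is fixed and large enough for the following standard facts
to hold in that interval \cite{SV}. Put $\varrho=|e^{is}-e^{is'}|$. A kernel
$A_1\log\varrho+A_2$, with $A_i$ of class $C^{r-2}$ and $A_1$ vanishing to order
$l\le4$ on the diagonal, defines an operator of order $-1-l$. Commuting a classical
Fourier multiplier with a $C^r$ function lowers its order by one.

\begin{lem}\label{lem:op}
For small $\lambda$ and small closed $h\in C^r$ there is an operator $\Lambda_h$,
equal for real $h$ to $\DN_\lambda$ in the arc length parameter, with the following
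properties.
\begin{enumerate}
\item $\Lambda_h-|D|$ has order $-1$, and norm at most $1/10$ on $L^2$.
\item $W_h:=\Lambda_h-\Lambda_0$ equals $c\lambda\br D^{-2}h$ up to order $-3$,
where $c$ is a real constant. As an operator of order $-2$, $W_{h^\natural}$ is
holomorphic in $h$.
\item For real $h$ there is a unitary operator $\mathcal U$, equal to
$1+ic\lambda\sgn(D)\br D^{-2}a$ up to order $-3$, such that
$\mathcal U\Lambda_h\mathcal U^*-\Lambda_0$ has order $-3$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d^2=|\gamma(s)-\gamma(s')|^2$. For complex $h$, replace $\bar\gamma$
throughout by a primitive of $e^{-i\phi}$. Then $d^2/\varrho^2$ is close to $1$. Both
it and $\varrho^{-2}\del_{\nu(s')}d^2$ are of class $C^{r-2}$ and holomorphic in $h$.
Moreover
\[
d^2=\varrho^2+O(\varrho^4),\qquad\del_{\nu(s')}d^2=\kappa(s)\varrho^2+O(\varrho^3).
\]
Use the fundamental solution
$-\frac1{4\pi}J_0(\sqrt\lambda\,d)\log(d^2/4)+E(\lambda d^2)$, where $E$ is entire and
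$E(0)=0$. Let $\mathcal S_h$ and $\mathcal K_h$ be its single and double layer
operators. For $\lambda=0$ and $h=0$, the eigenvalues of $\mathcal S_h$ are $\log2$ and
$1/(2|n|)$. So $\mathcal S_h$ has an inverse of order $1$ for small data. We put
$\Lambda_h=\mathcal S_h^{-1}(\frac12+\mathcal K_h)$, which is $\DN_\lambda$ for real
$h$ by Green's formula. Then
\[
W_h=\mathcal S_h^{-1}\big[(\mathcal K_h-\mathcal K_0)-(\mathcal S_h-\mathcal S_0)\Lambda_0\big].
\]
The analogous identity comparing with $\lambda=0$, $h=0$ gives (1), because there the
coefficients of $\log\varrho$ in both differences are $O(\varrho^2)$. In
$\mathcal S_h-\mathcal S_0$ this coefficient is $O(\varrho^4)$. In
$\mathcal K_h-\mathcal K_0$ it is a real multiple of $\lambda h(s)\varrho^2$, up to
$O(\varrho^3)$. The kernel $\varrho^2\log\varrho$ defines a real multiple of
$\br D^{-3}$ up to order $-4$, and $\mathcal S_h^{-1}=2|D|$ up to order $-1$. This
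gives (2).

Let $\Theta$ be the skew-adjoint part of $ic\lambda\sgn(D)\br D^{-2}a$. It differs
from that operator by order $-3$. Since $[|D|,a]=-i\sgn(D)h$ up to order $-1$, we
have $[\Lambda_0,\Theta]=W_h$ up to order $-3$. So $\mathcal U=e^\Theta$ satisfies (3).
\end{proof}

We write $\Lambda_0e_n=d_ne_n$, so that $d_n=d_{-n}=|n|+O(1/\br n)$. For $j\ge1$ the
circle $|\zeta-j|=1/2$ encloses exactly two eigenvalues of $\Lambda_h$. Put
\[
\mu_j=\tfrac12(\sigma_{2j-1}+\sigma_{2j}),\qquad\Gamma_j=(\sigma_{2j}-\sigma_{2j-1})^2 .
\]
The functions $\mu_j(h^\natural)-j$ and $\Gamma_j(h^\natural)$ are holomorphic and
uniformly bounded on a fixed ball of $C^r$. With $\delta_0=\sum e_n$ and
$\delta_\pi=\sum(-1)^ne_n$, we also define
\[
q_0(h)=\br{W_h\delta_0,\delta_0},\qquad q_\pi(h)=\br{W_h\delta_\pi,\delta_\pi}.
\]

\subsection{Variation of the operator}

Let $\gamma^t$ be a smooth family of curves parametrised by arc length, and write
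$\dot\gamma=v\nu$ with $\nu=-ie^{i\phi}$ and $v=V+iY$. Thus $V$ is the normal velocity
and $Y$ the tangential one. Differentiating $\gamma'=e^{i\phi}$ gives
\begin{equation}\label{eq:v}
v'+i\kappa v=-\dot\phi,\qquad\text{and hence}\qquad\av\kappa V=0 .
\end{equation}
The next lemma is Hadamard's variational formula in this parametrisation.

\begin{lem}\label{lem:hadamard}
For a fixed smooth function $u$,
\begin{equation}\label{eq:hadamard}
\dot\Lambda u=(Y\Lambda u-Vu')'-\lambda Vu-\Lambda(V\Lambda u+Yu').
\end{equation}
Suppose that $\Lambda u=\sigma u$ at $t=0$. Put $f=\dot\Lambda u$, $g=\sigma Vu+Yu'$,
$\CD_1=|u'|^2-(\sigma^2+\lambda)|u|^2$ and $\CD_2=\sigma(|u|^2)'$. Then, at $t=0$,
\[
\br{\dot\Lambda u,u}=\av(V\CD_1-Y\CD_2),\qquad
\br{\ddot\Lambda u,u}=\av(\dot V\CD_1-\dot Y\CD_2)-2\re\br{f,g}.
\]
\end{lem}

\begin{proof}
Let $U$ solve the Helmholtz equation with $U\circ\gamma^t=u$. Then $\dot U$ has
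boundary value $-V\Lambda u-Yu'$. Differentiating
$\int(|\nabla U|^2-\lambda|U|^2)$ over the moving domain gives
\[
\br{\dot\Lambda u,u}=\av\big[V(|u'|^2-|\Lambda u|^2-\lambda|u|^2)-2Y\re(u'\,\overline{\Lambda u})\big].
\]
Polarising gives \eqref{eq:hadamard}. Differentiating once more gives the last
formula.
\end{proof}

\section{Eigenvalue asymptotics beyond all orders}\label{sec:beyond}

\subsection{Admissible curvatures}

Let $k_0=4r$ and $N_1=\dots=N_{k_0}=1$. For $k>k_0$, let $N_k$ be powers of two with
$N_{k+1}\ge N_k^2$ and $\log N_k\ge k$. Put
\[
w_n=\prod_{k\ge1}(1+|n|/N_k)^{-1}.
\]
This sequence decays faster than every power. \emph{No constant below depends on the
choice of the $N_k$.} We may therefore assume, finitely many times, that each $N_k$
with $k>k_0$ exceeds a bound depending on $k$. We refer to this as taking the $N_k$ large.

Comparing the factors one by one gives
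\begin{equation}\label{eq:w}
w_n\le C_kw_j(j/n)^k\qquad(n\ge1,\ N_k\le j\le N_{k+1}).
\end{equation}
In particular $c_kj^{-k}\le w_j\le j^{-k_0}$ for such $j$. The sequence
$\tilde w_n=\br n^{k_0}w_n$ satisfies $\tilde w_n\tilde w_{n'}\le\tilde w_{n+n'}$.
Hence the functions with $\sup|\hat f_n|/w_n<\infty$ form an algebra
$\CA\subset C^\infty$, with $\|fg\|_\CA\le C\|f\|_\CA\|g\|_\CA$.

\begin{lem}\label{lem:multi}
Let $l\ge2$ and $b_1,\dots,b_l\ge0$. Suppose that the sum of any two of the $b_i$ is at
most $b$, and that $\sum b_i\le b+20$. Then
\[
\sum_{\substack{n_1+\dots+n_l=0\\ \max|n_i|=P}}\ \prod_i\br{n_i}^{b_i}w_{n_i}\le C_{l,b}\br P^bw_P^2 .
\]
\end{lem}

\begin{proof}
Order the frequencies so that $P=|n_1|\ge|n_2|\ge\dots$. Then $|n_2|\ge P/l$ and
$\prod_{i\ge2}\tilde w_{n_i}\le\tilde w_P$. Each term is thus at most
$C\br P^bw_P^2\prod_{i\ge3}\br{n_i}^{20-k_0}$. Now sum over $n_3,\dots,n_l$.
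\end{proof}

For a sequence $x$, write $\nabla x_n=x_n-x_{n-2}$.

\begin{defi}
A closed function $h$, small in $C^r$, is \emph{admissible} if
$a^{(l)}(0)=a^{(l)}(\pi)=0$ for $0\le l\le7$, and $h=h_{\rm loc}+h_{\rm rem}$, where
both terms have mean zero and, for $n\ge1$,
\[
(\hat h_{\rm loc})_{\pm n}=w_ne^{\pm i(-1)^n\theta_n},\qquad
|(\hat h_{\rm rem})_{\pm n}|\le Cw_nn^{-5/4}.
\]
Here $|\theta_n|\le2$, $\theta_{2n+1}=\theta_{2n}$, and
$|\nabla^l\theta_n|\le Cn^{-0.9l}$ for $1\le l\le5$. The constant $C$ is fixed.
\end{defi}

The high frequencies of $h_{\rm loc}$ are concentrated at $0$ and $\pi$, where the
curve is nearly circular. We use this in the following form.
\begin{itemize}
\item[(L)] Each of $a,h,h',h''$ equals $(1-e_2)^5F$ for some $F$ with
$|\hat F_n|\le C\br n^7w_n$. Multiplication by $1-e_2$ acts on Fourier coefficients
as $\nabla$, and $|\nabla^l(\hat h_{\rm loc})_n|\le Cw_n\br n^{-0.9l}$ for $l\le5$.
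\end{itemize}
Indeed, dividing a function which vanishes at $0$ and $\pi$ by $1-e_2$ replaces its
coefficients by tail sums. The last bound uses $\sum_k(N_k+n)^{-1}=O(n^{-1}\log n)$.

\subsection{Statement of the asymptotics}

By its weight, $c_n$ is a linear combination of
\begin{equation}\label{eq:types}
\begin{gathered}
\text{a constant,\quad terms $\av(h^{(d/2)})^2$ with $d\le n-3$ even,}\\
\text{averages of monomials of degree $\ge3$ in $h$ with $d\le n-4$ derivatives.}
\end{gathered}
\end{equation}
Let $k>k_0$ and $N_k\le j<N_{k+1}$. If $3\le n\le2k+2$, then $d\le2k-2$, so Lemma
\ref{lem:multi} and \eqref{eq:w} give $|c_n|\le C_kj^{n-3}$. Taking the $N_k$ large,
the equation
\[
\sigma+\sum_{n\le2k+2}c_n(h)\sigma^{-n}=j
\]
has a unique root $\sigma_j^*(h)$ in $|\sigma-j|<1/2$. Define
\[
\mathcal M_j(h)=\mu_j-\sigma_j^*-\frac{w_j^2}{j^2}\big(q_0\cos^2\theta_j+q_\pi\sin^2\theta_j\big),
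\qquad K_{j,n}=\frac{2j^2(n-j)_+}{n^3(2j-n)},
\]
with $K_{j,2j}=0$.

\begin{prop}\label{prop:beyond}
Let $h,\tilde h$ be real and admissible, and suppose that
$T_n=|\hat h_n|^2-|\hat{\tilde h}_n|^2$ satisfies $|T_n|\le Cw_n^2n^{-2}$. Then, for
$N_k\le j<N_{k+1}$,
\begin{align*}
\Gamma_j(h)-\Gamma_j(\tilde h)&=T_{2j}+O_k(w_j^2j^{-2.2}),\\
\mathcal M_j(h)-\mathcal M_j(\tilde h)&=\sum_{n\ge1}K_{j,n}T_n+O_k(w_j^2j^{-2.2}).
\end{align*}
\end{prop}

\subsection{Proof of Proposition \ref{prop:beyond}}

Put $w=w_j$ and $B=j^{1-\beta}$, where $\beta>0$ will depend only on $k$. We may
assume that $j$ is large in terms of $k$. We write $\tO(A)$ for a quantity bounded by
$C(j/B)^{C'}A$, where $C'$ depends only on $k$, and $C$ on $k$ and $\beta$. Thus
$\log j=\tO(1)$, and $w_n=\tO(w)(1+n/j)^{-k}$ for $n\ge B/2$.

Call a quantity \emph{harmless} if it equals
$\sum_{n\ge1}m_n|\hat h_n|^2+\tO(w^2j^{-9/4})$, where the $m_n$ do not depend on $h$
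and
\[
\sum|m_n|w_n^2n^{-2}=\tO(w^2j^{-9/4}).
\]
We shall prove that
\begin{equation}\label{eq:goal}
\Gamma_j-|\hat h_{2j}|^2\quad\text{and}\quad\mathcal M_j-\sum_nK_{j,n}|\hat h_n|^2\quad\text{are harmless.}
\end{equation}
The proposition then follows by subtracting and taking $\beta$ small.

We write $f=O_*(A)$ if $\hat f_n=\tO(A)(1+|n|/j)^{-10}$. Multiplication by $F$ costs
a factor $\sum\br n^{10}|\hat F_n|$ in such a bound. Applying $\del_s$ or $\Lambda_0$
costs a factor $j$ and lowers the exponent $10$ by one. This happens at most twice,
and we keep the same notation. If $f=O_*(A)$, then $\|f\|_{H^{-1/2}}=\tO(A)$.

\medskip\noindent\textbf{Step 1: Truncation.}
Let $\eta=(1-\chi(D/B))h$, and consider the path
\[
h^t=(h-(1-t)\eta)^\natural=h-(1-t)\eta+2\re(z(t)e_1),\qquad z(1)=0 .
\]
The function $(e^{i\phi})'$ is bounded in $\CA$ along the path. Differentiating
$\av e^{i\phi}=0$ therefore gives
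\begin{equation}\label{eq:z}
|z|+|\dot z|\le C\sum_{n\ge B}w_n^2n^{-2}=\tO(w^2/j).
\end{equation}
We have $\|\eta\|_{C^r}=\tO(j^{r+1}w)$ and $w\le j^{-4r}$. By Cauchy's estimates,
\begin{equation}\label{eq:taylor}
\mu_j(h)=\mu_j(h^0)+\dot\mu_j+\tfrac12\ddot\mu_j+\tO(w^2j^{-3}).
\end{equation}
From now on, dots denote derivatives at $t=0$, and $\kappa,\phi,\Lambda,W,\mathcal U$
refer to $h^0$. As multipliers of $O_*$ bounds, $h^0-h$ and its primitive cost only
$\tO(j^{11}w)$. So (L) may also be used for multiplication by $h^0$ and its primitive,
and we now write $a=\del^{-1}h^0$.

\medskip\noindent\textbf{Step 2: The truncated curve.}
The function $h^0$ has frequencies at most $2B$. Its curve extends conformally to a
strip of width $1/B$, on which the derivatives of $G$ of order $l$ are $O(B^l)$. The
$n$th terms of the series in Lemma \ref{lem:wkb} are thus $O((B/j)^n)$. Truncate
them at order $M$ and cut off in the strip, as in Section \ref{sec:rule}. We obtain a
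normalised function $u$, proportional to $\exp(i\int p)$, and a number $\sigma$ with
\[
\sigma+\sum_{n\le M}c_n(h^0)\sigma^{-n}=j,\qquad
\|(\Lambda-\sigma)u\|_{H^2}+|\br{u,\bar u}|\le C_Mj^C(B/j)^M .
\]
Choose $M=M(k,\beta)$ so that the right-hand side is $O(w^3)$. Up to errors which we
may ignore, $u$ and $\bar u$ are then an orthonormal basis of eigenfunctions for the
$j$th pair, with eigenvalue $\mu_j(h^0)=\sigma$. Since $c_1,c_2$ are the same as for
the disk, $\sigma=d_j+O(j^{-3})$.

For $n\ge3$, the polynomial $p_n$ is a multiple of $\kappa^{(n-2)}$ plus monomials with at
most $n-3$ derivatives. Each derivative costs a factor $2B$ in $\CA$. Hence
\[
p=\sigma+\frac\lambda{2\sigma}-\frac{\lambda\kappa}{2\sigma^2}+j^{-3}m(D)\kappa'+O_\CA(j^{-3}).
\]
Here $m$, like $m_1$ and $m_2$ below, is a multiplier which is independent of $h$ and bounded
on $|n|\le2B$. It follows that
\begin{gather}
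u\ \text{ and }\ \frac{u'}{ij}\ \text{ both equal }\
e_j\Big(1-\frac{i\lambda a}{2j^2}+O_\CA(j^{-3})\Big),\label{eq:u}\\
\CD_1=-\frac{\lambda\kappa}\sigma+\frac{m_1(D)\kappa'}{j^2}+O_\CA(j^{-2}),\qquad
\CD_2=\frac{m_2(D)\kappa'}{j^2}+O_\CA(j^{-2}).\label{eq:D}
\end{gather}

We claim that $\sigma-\sigma_j^*$ is harmless. Consider
\[
\Xi(\sigma)=\sum_{n=3}^{2k+2}\big(c_n(h^0)-c_n(h)\big)\sigma^{-n}+\sum_{n=2k+3}^Mc_n(h^0)\sigma^{-n}.
\]
By \eqref{eq:z}, the term $z(0)$ contributes $\tO(w^2j^{-4})$. Apart from this, the
first sum involves only products of Fourier coefficients whose largest frequency
$P$ is at least $B$, and the second only those with $P\le2B$. By Lemma
\ref{lem:multi} and \eqref{eq:w}, a term of \eqref{eq:types} with $d$ derivatives
contributes to these sums at most a constant times
\[
j^{-n}\sum_{P\ge B}P^dw_P^2=\tO(w^2j^{d+1-n}),\quad
j^{-n}\sum_{P\le2B}P^dw_P^2=\tO\big(w^2(j^{d+1-n}+j^{2k-n})\big),
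\]
respectively. The constants contribute $O(j^{-2k-3})$. So the constants and the terms of degree at least three
give $\tO(w^2j^{-3})$. The quadratic terms are $\tO(w^2j^{-2})$, and they are harmless by
the same bounds with $d-2$ in place of $d$. Finally,
\[
\sigma-\sigma_j^*=-\Xi(\sigma)(1+O(j^{-2}))=-\Xi(j)+\tO(w^2j^{-4}),
\]
which proves the claim.

\medskip\noindent\textbf{Step 3: The velocity.}
On the disk, the velocity corresponding to $\eta$ would be
\[
v^\circ=V^\circ+iY^\circ=\sum_{|n|\ge B}\frac{\hat\eta_n}{n(n+1)}e_n=O_*(wj^{-2}).
\]
Using (L) for the part coming from $h_{\rm loc}$, and the size of $h_{\rm rem}$ for
the other part, we get
\begin{equation}\label{eq:loc}
av^\circ,\ h^0v^\circ=O_*(wj^{-13/4}).
\end{equation}
By \eqref{eq:v},
\[
\big(e^{i\phi}(v-v^\circ)\big)'=-e^{i\phi}\big(ih^0v^\circ+2\del^{-1}\re(\dot ze_1)\big).
\]
The right-hand side is $O_*(wj^{-13/4})$. Its Fourier coefficients with $|n|\le B/2$ are
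$\tO(w^2/j)$, by \eqref{eq:z} and because $e^{i\phi}h^0$ is bounded in $\CA$ while
$v^\circ$ has frequencies at least $B$. Position the curves so that $\av\gamma^t$ is
linear in $t$ and $\av e^{i\phi}(v-v^\circ)=0$ at $t=0$. Integrating, we find
\begin{equation}\label{eq:vv}
v-v^\circ=O_*(wj^{-17/4}),\qquad
\av(v-v^\circ)F=\tO(w^2/j)\ \text{ if }|\hat F_n|\le C\br nw_n .
\end{equation}
Also $\av v^\circ F=\tO(w^2/j)$ if $F$ is bounded in $\CA$. Now Lemma
\ref{lem:hadamard}, \eqref{eq:D} and $\av\kappa V=0$ give
\[
\dot\mu_j=j^{-2}\av\big(V^\circ m_1(D)\kappa'-Y^\circ m_2(D)\kappa'\big)+\tO(w^2j^{-3}).
\]
The main term is a combination of the $|\hat h_n|^2$, $B\le n\le2B$, with
coefficients $\tO(j^{-3})$. So $\dot\mu_j$ is harmless.

Differentiating $\av e^{i\phi}=0$ twice gives
$\|\ddot\phi\|_\infty\le C\|\dot\phi\|^2_{L^2}=\tO(w^2/j)$. Since
$\ddot\gamma'=(i\ddot\phi-\dot\phi^2)e^{i\phi}$ and
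$\dot v=\ddot\gamma/\nu-i\dot\phi v$, we get $\|\dot v\|_{L^1}=\tO(w^2/j)$. Using
\eqref{eq:D}, \eqref{eq:vv} and $\av\kappa\dot V=-\av\dot\kappa V$, we obtain
\[
\av(\dot V\CD_1-\dot Y\CD_2)=\lambda j^{-1}\av\eta V^\circ+\tO(w^2j^{-3}),
\]
which is harmless too. Second order perturbation theory and Lemma
\ref{lem:hadamard} now turn \eqref{eq:taylor} into
\begin{equation}\label{eq:second}
\mu_j(h)-\sigma_j^*=-\re\br{f,g}-\br{Rf,f}+\text{harmless},
\end{equation}
where $R$ is the reduced resolvent
\[
R=\frac1{2\pi i}\oint_{|\zeta-j|=1/2}(\Lambda-\zeta)^{-1}\frac{d\zeta}{\zeta-\sigma}.
\]
Here $u$ and $\bar u$ contribute equally, because the operators are real. For the same
reason, the matrix of $\dot\Lambda$ in the basis $u,\bar u$ has equal diagonal entries.
First order perturbation theory thus gives
\begin{equation}\label{eq:first}
\Gamma_j(h)^{1/2}=2|\br{f,\bar u}|+\tO(wj^{-3}).
\end{equation}

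\medskip\noindent\textbf{Step 4: Comparison with the disk.}
By \eqref{eq:hadamard}, $f=\tilde g'-\lambda Vu-\Lambda_0g-Wg$, where
$\tilde g=\sigma Yu-Vu'$. Define $g^\circ,\tilde g^\circ,f^\circ,R^\circ$ by replacing
$v,u,\sigma,\Lambda$ with $v^\circ,e_j,d_j,\Lambda_0$. Then
$g^\circ,\tilde g^\circ=O_*(w/j)$. Also $f^\circ=O_*(w)$, and
$\hat f^\circ_n=\tO(w\br n/j)$. By \eqref{eq:u}, \eqref{eq:loc} and \eqref{eq:vv}, the
functions $g-g^\circ$, $\tilde g-\tilde g^\circ$ and $Vu-V^\circ e_j$ are
$O_*(wj^{-13/4})$. Therefore
\begin{equation}\label{eq:f}
f=f^\circ+f_1-Wg,\qquad f_1=O_*(wj^{-9/4}),\qquad\|Wg\|_{H^{3/2}}=\tO(w/j).
\end{equation}
The commutators of $a$ with $\del_s$ and $\Lambda_0$ have order zero, so
\eqref{eq:loc} also gives
\begin{equation}\label{eq:af}
\|af^\circ\|_{H^{-1/2}}=\tO(w/j).
\end{equation}
From \eqref{eq:u}, \eqref{eq:f} and \eqref{eq:af} we read off
\begin{align}
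\br{f,\bar u}&=\hat f^\circ_{-j}+\tO(wj^{-9/4}),\label{eq:c1}\\
\br{f,g}&=\br{f^\circ,g^\circ}-\br{W_hg^\circ,g^\circ}+\tO(w^2j^{-9/4}).\label{eq:c2}
\end{align}
In the second line we also used $W-W_h=O(\|\eta\|_{C^r})$. We claim that
\begin{equation}\label{eq:c3}
\br{Rf,f}=\br{R^\circ f^\circ,f^\circ}+\tO(w^2j^{-9/4}).
\end{equation}
Since $\|f\|_{H^{-3/2}}=\tO(w/j)$, Lemma \ref{lem:op}(3) together with \eqref{eq:f} and
\eqref{eq:af} gives
\[
\mathcal Uf=f^\circ+f_1+f_2,\qquad\|f_2\|_{H^{3/2}}=\tO(w/j).
\]
On the contour, $R_\zeta=(\Lambda_0-\zeta)^{-1}$ is a multiplier of size
$O(1/\br{|n|-j})$. Considering $|n|\le j/2$ and $|n|>j/2$ separately, we see that
$R_\zeta f^\circ$, $R_\zeta f_1$ and $R_\zeta f_2$ are $\tO(wj^{-3/2})$ in $H^{-3/2}$.
By the resolvent identity,
$\mathcal U(\Lambda-\zeta)^{-1}\mathcal U^*=R_\zeta+R_\zeta Q_\zeta R_\zeta$, where
$Q_\zeta:H^{-3/2}\to H^{3/2}$ is uniformly bounded. In
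$\br{(\Lambda-\zeta)^{-1}f,f}$, the term with $Q_\zeta$ is thus $\tO(w^2j^{-3})$. The
remaining terms containing $f_2$ are $\tO(w^2j^{-5/2})$, and those containing $f_1$ are
$\tO(w^2j^{-9/4})$. What is left is $\br{R_\zeta f^\circ,f^\circ}=\tO(w^2)$. As
$\sigma-d_j=O(j^{-3})$, this proves \eqref{eq:c3}.

\medskip\noindent\textbf{Step 5: Computation on the disk.}
If $d_n$ is replaced by $|n|$ and $\lambda$ by $0$, the formulas for $g^\circ$ and
$f^\circ$ become
\begin{equation}\label{eq:model}
g^\circ=jv^\circ e_j,\qquad f^\circ=(D-|D|)g^\circ .
\end{equation}
Hence, in general, with $l=j+n$,
\[
\hat g^\circ_l=\Big(\frac j{n^2}+\tO(j^{-2})\Big)\hat\eta_n,\qquad
\hat f^\circ_l=\Big(\frac{j(l-|l|)}{n^2}+\tO(j^{-1})\Big)\hat\eta_n ,
\]
and the factors in brackets do not depend on $h$. In particular
$\hat f^\circ_{-j}=(-\frac12+\tO(1/j))\hat h_{-2j}$. With \eqref{eq:first} and
\eqref{eq:c1}, this proves \eqref{eq:goal} for $\Gamma_j$.

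For $n>j$ with $n\ne2j$,
\[
\frac{2j^2(n-j)}{n^4}-\frac{4j^2(n-j)^2}{n^4(n-2j)}=K_{j,n}.
\]
Since $d_l-d_j=(|l|-j)(1+O(1/j))$, it follows that
\[
-\re\br{f^\circ,g^\circ}-\br{R^\circ f^\circ,f^\circ}
=\sum_{n\ge B}\Big(K_{j,n}+\tO\big(j^{-2}+j^{-1}\br{n-2j}^{-1}\big)\Big)|\hat\eta_n|^2 .
\]
This is $\sum K_{j,n}|\hat h_n|^2$ plus a harmless quantity.

Finally, for $|l|\le j^{0.9}$, admissibility gives
\[
\hat g^\circ_l=\frac wj\Big(\cos\theta_j-i(-1)^{j+l}\sin\theta_j+\tO(\br lj^{-0.9})\Big).
\]
So $g^\circ=\frac wj(\cos\theta_j\,\delta_0-i(-1)^j\sin\theta_j\,\delta_\pi)$ up to
$\tO(wj^{-1.45})$ in $H^{-1}$. Because $W_h$ is real and symmetric, the cross terms
cancel, and
\[
\br{W_hg^\circ,g^\circ}=\frac{w^2}{j^2}\big(q_0\cos^2\theta_j+q_\pi\sin^2\theta_j\big)+\tO(w^2j^{-2.45}).
\]
Together with \eqref{eq:second}, \eqref{eq:c2} and \eqref{eq:c3}, this completes the proof of
\eqref{eq:goal}. \qed

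\section{Isospectral deformations}\label{sec:deform}

\subsection{The low frequencies}

\begin{lem}\label{lem:low}
There is a finite-dimensional space of trigonometric polynomials of mean zero with the
following property. Let $\lambda$, $\eps>0$ and $h^\flat\in C^r$ be small, with
$\av h^\flat=0$. Then one can add to $h^\flat$ a small element of this space so that the
sum $h$ is closed and
\[
a^{(l)}(0)=a^{(l)}(\pi)=0\ \ (0\le l\le7),\qquad\hat h_{\pm2}=\eps,\qquad q_0=0,\qquad q_\pi=\eps .
\]
The function $h$ is holomorphic in $h^\flat$, and real when $h^\flat$ is real.
\end{lem}

\begin{proof}
Extend $q_0,q_\pi$ to all small $h$ through $h^\natural$. By the implicit function
theorem, it suffices to show that the conditions have independent differentials at
$\lambda=0$, $h=0$. By \eqref{eq:hadamard} and \eqref{eq:model}, the derivative of $W$
in a direction $\eta$ annihilates $e_0$, and for $j\ge1$
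\[
\dot We_j=-\sum_{l\ge1}\frac{2jl\,\hat\eta_{-j-l}}{(j+l)(j+l-1)}\,e_{-l}.
\]
The values on $e_{-j}$ follow by conjugation. As $\sum_{j+l=n}jl=(n^3-n)/6$, the
differentials of $q_0$ and $q_\pi$ are
$-\frac13\sum_{|n|\ge2}(\pm1)^n(|n|+1)\hat\eta_n$. The other differentials are
multiples of $\hat\eta_{\pm1}$, $\hat\eta_{\pm2}$ and
$\sum_{n\ne0}(\pm1)^nn^{l-1}\hat\eta_n$. They are all independent, because $|n|+1$ does
not agree with a Laurent polynomial on both ends of $\Z$.
\end{proof}

Fix such $\lambda$ and $\eps$. Fix also $n_0$, larger than all frequencies in this space,
such that $\sum_{n\ge n_0}n^{r-k_0}$ is sufficiently small.

\subsection{The local invariants}

Substitute $\kappa=1+h$ in Theorem \ref{thm:rule}(B) and (C), and divide by $\lambda$.
This makes sense for $\lambda=0$ too, as $c_n$ is a polynomial divisible by $\lambda$.
Subtract constants and multiples of the preceding odd coefficients to remove
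the unwanted quadratic terms. After normalisation, $c_{2m+3}$ and $c_{2m+4}$ become, for $m\ge1$,
\[
I_m=\av\big((h^{(m)})^2+\dots\big),\qquad J_m=\av\big(h(h^{(m)})^2+\dots\big).
\]
The dots now stand for reduced monomials of degree at least $3$ in
$h,\dots,h^{(m-1)}$, with at most $2m$ derivatives in total. Each of $c_{2m+3}$ and
$c_{2m+4}$ is determined by $I_m$ or $J_m$, respectively, and the preceding coefficients.

\begin{lem}\label{lem:IJ}
For admissible $h$, possibly complex-valued, and $m>k_0$, both
$I_m-\av(h^{(m)})^2$ and $J_m-\av h(h_{\rm rem}^{(m)})^2$ are
$O_m\big(\sum_{n\ge1}n^{2m-4}w_n^2\big)$.
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:multi} with $b=2m-4$. It applies directly to the monomials
which contain no derivative of order above $m-2$. Any other monomial in the dots is
$(h^{(m-1)})^2$ times a non-empty product of factors $h,h',h''$, with at most two
derivatives in all. Write
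\[
(h^{(l)})^2=(h_{\rm rem}^{(l)})^2+h_{\rm loc}^{(l)}\,(h+h_{\rm rem})^{(l)} .
\]
For $l=m-1$, both factors of the first term have exponent $m-9/4$. In the second
term, use (L) to move $(1-e_2)^5$ from a factor $h$, $h'$ or $h''$ onto
$h_{\rm loc}^{(l)}$. The three exponents concerned become $7$, $l-4.5$ and $l$. Lemma
\ref{lem:multi} applies in both cases. The second argument also works for $l=m$, and so
covers the leading term of $J_m$.
\end{proof}

Put $Z_m=N_m^{2m}w_{N_m}^2$. Applying \eqref{eq:w} with $j=N_m$ and $k=m-1,m$ gives
\begin{equation}\label{eq:peak}
n^{2m}w_n^2\le C_mZ_m\min\big(1,(n/N_m)^2\big).
\end{equation}
In particular,
\begin{equation}\label{eq:peaksum}
\sum_{n\ge1}n^{2m-b}w_n^2\le C_{m,b}Z_mN_m^{1-b}\qquad(1<b<3).
\end{equation}

\subsection{Inverting the Hilbert transform}

\begin{lem}\label{lem:hilbert}
For large $N$ there are real sequences $H_N$ on the odd integers and $\rho_N$ on $\Z$,
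supported in $[-N/5,N/5]$, with the following properties. The sequence $H_N$ is odd,
$\sum|H_N(x)|\le C\log N$ and $\sum|xH_N(x)|\le CN^{0.9}$. For $0\le l\le5$, the $l$th differences of
$\rho_N$ have $\ell^1$ norm at most $CN^{-0.9l}$. Finally, uniformly in $n\in\Z$,
\[
\sum_{x\ \rm odd}\frac{H_N(x)}{4(2n-x)}=\mathbf 1_{n=0}-\rho_N(n)+O(N^{-10}).
\]
\end{lem}

\begin{proof}
We have $\sum_{x\ \rm odd}e^{-ix\zeta}/x=-\frac{i\pi}2\sgn(\sin\zeta)$. So the identity
is exact for the sequences defined by
\begin{align*}
\sum\rho(n)e^{-2in\zeta}&=\chi(N^{0.9}\sin\zeta),\\
\sum H(x)e^{-ix\zeta}&=\frac{8i}\pi\sgn(\sin\zeta)\big(1-\chi(N^{0.9}\sin\zeta)\big).
\end{align*}
Integrating by parts shows that $|xH(x)|$, and $N^{0.9(l+1)}$ times the $l$th difference of
$\rho$, are at most $C_A(1+|x|/N^{0.9})^{-A}$ for every $A$. It remains to multiply
both sequences by $\chi(10x/N)$.
\end{proof}

\subsection{The family of curves}

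Let $N_*=N_{k_0+1}$, which we take larger than $2n_0$. The parameters are
$\vartheta=(\vartheta_m)\in\ell^2$ and
\[
X=(x_j^\Gamma,x_j^\mu,x_m^I,x_m^J)\in\ell^\infty,\qquad j\ge N_*,\quad m>k_0 .
\]
Both range over the complex unit ball. For $N=N_*,2N_*,4N_*,\dots$, put
\[
F^N_j=x_j^\mu w_j^2j^{-2.02}\,\mathbf 1_{[N,2N)}(j).
\]
The squared moduli are changed by $T=T^\Gamma+T^I+\sum_NT^N$, where
\begin{align*}
T^\Gamma_{2j}&=x_j^\Gamma w_j^2j^{-2.1}&&(j\ge N_*),\\
T^I_n&=x_m^IZ_mN_m^{-2.05}n^{-2m}&&(n\text{ odd},\ N_m<n<2N_m),\\
T^N_n&=\textstyle\sum_jH_N(n-2j)F^N_j&&(n\text{ odd}).
\end{align*}
The phases are determined by
\begin{gather*}
\psi_j=\frac{j^2}{\eps w_j^2}\sum_N(\rho_N*F^N)_j,\qquad\theta_{2j}=\theta_{2j+1}=\frac\pi4+\psi_{2j},\\
\alpha_{N_m}=N_m^{-5/4},\qquad\alpha_{N_m+2}=x_m^JN_m^{-5/4},\qquad\alpha_{2N_m}=\vartheta_mN_m^{-3}.
\end{gather*}
All entries not listed are zero. Define $h^\flat$ by
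\[
\hat h^\flat_{\pm n}=(w_n^2+T_n)^{1/2}\exp\big(\pm i((-1)^n\theta_n+\alpha_n)\big)\qquad(n\ge n_0),
\]
with all other coefficients zero. Let $h=h(X,\vartheta)$ be given by Lemma
\ref{lem:low}, and let $\tilde h=h(0,0)$.

For $j<N_{k+1}$ and $l\le5$, the $l$th differences of $\psi$ at $j$ are
$O_k(j^{-0.02-0.9l})$. Taking the $N_k$ large absorbs such constants. We may thus assume that
these differences are at most $j^{-0.9l}/10$, and that
\begin{equation}\label{eq:T}
|T^\Gamma_n|\le w_n^2n^{-2.09},\qquad|T^I_n|\le w_n^2n^{-2.04},\qquad|T_n|\le w_n^2n^{-2}.
\end{equation}
Hence $h$ is admissible, with a constant independent of the $N_k$. It is a bounded
holomorphic function of $(X,\vartheta)$ with values in $\CA$.

Write $[Q]=Q(h)-Q(\tilde h)$, and define $\CF(X,\vartheta)$ by
\[
\CF_j^\Gamma=\frac{[\Gamma_j]}{w_j^2j^{-2.1}},\quad
\CF_j^\mu=\frac{[\mu_j-\sigma_j^*]}{w_j^2j^{-2.02}},\quad
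\CF_m^I=\frac{[I_m]}{Z_mN_m^{-1.05}},\quad
\CF_m^J=\frac{[J_{m+1}]}{4\eps Z_mN_m^{-1/2}} .
\]

\begin{prop}\label{prop:identity}
If the $N_k$ are large, then
\begin{align*}
|\CF_j^\Gamma-x_j^\Gamma|+|\CF_j^\mu-x_j^\mu|&\le j^{-0.01}&&\text{for real }(X,\vartheta),\\
|\CF_m^I-x_m^I|+|\CF_m^J-x_m^J|&\le N_m^{-0.01}&&\text{for complex }(X,\vartheta).
\end{align*}
\end{prop}

\begin{proof}
It suffices to obtain better exponents, with constants depending on $k$ or $m$.

\emph{Widths.} Proposition \ref{prop:beyond} gives
$\CF_j^\Gamma=x_j^\Gamma+O_k(j^{-0.1})$.

\emph{Centres.} We have $\sin^2\theta_j=\frac12+\psi_j+O_k(j^{-0.06})$ and
$\sum_n|K_{j,n}|=O(\log j)$. Proposition \ref{prop:beyond} and \eqref{eq:T} therefore give
\[
[\mu_j-\sigma_j^*]=\sum_N\Big(\sum_nK_{j,n}T_n^N+(\rho_N*F^N)_j\Big)+O_k(w_j^2j^{-2.04}\log j).
\]
Only the terms with $N>j/5$ can be non-zero. For odd $n$,
\[
K_{j,n}=\frac1{4(2j-n)}+\frac1nK_1(j/n),\qquad K_1(x)=\frac{2x^2(1-x)_+-\frac14}{2x-1},
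\]
and $K_1$ is bounded and Lipschitz on $[0,\infty)$. On the support of $T^N$, the second
term has Lipschitz constant $O(N^{-2})$ in $n$. Since $H_N$ has sum zero, this term
contributes $O(N^{-0.1}\sup|F^N|)$. By Lemma \ref{lem:hilbert}, the $N$th bracket is
thus $F_j^N+O(w_N^2N^{-2.12})$. Summing over $N>j/5$ gives
$\CF_j^\mu=x_j^\mu+O_k(j^{-0.02}\log j)$.

\emph{The invariants $I_m$.} By Lemma \ref{lem:IJ}, \eqref{eq:peak} and \eqref{eq:peaksum},
\[
[I_m]=2\sum_nn^{2m}T_n+O_m(Z_mN_m^{-1.5}).
\]
The part of $T^I$ in $(N_m,2N_m)$ contributes exactly $x_m^IZ_mN_m^{-1.05}$. The rest of $T^I$
contributes $O_m(Z_mN_m^{-1.5})$, by \eqref{eq:peak} and $N_{i+1}\ge N_i^2$. The sequence
$T^\Gamma$ contributes $O_m(Z_mN_m^{-1.09})$. Using again that $H_N$ has sum zero, $T^N$
contributes $O_m(N^{2m-1.12}w_N^2)$, and by \eqref{eq:peak} these bounds add up to
$O_m(Z_mN_m^{-1.12})$. So $\CF_m^I=x_m^I+O_m(N_m^{-0.04})$.

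\emph{The invariants $J_{m+1}$.} By Lemma \ref{lem:IJ} and \eqref{eq:peaksum},
\[
J_{m+1}=\av h(h_{\rm rem}^{(m+1)})^2+O_m(Z_m/N_m).
\]
Write $h_{\rm rem}=y+y_1$, where $y$ has the coefficients
$(\hat h_{\rm loc})_{\pm n}(e^{\pm i\alpha_n}-1)$ at the frequencies $n=N_i$ and $N_i+2$, $i>k_0$, and no others.
The coefficients of $y_1$ are $O(w_n\br n^{-2})$.

Expand the average in Fourier coefficients. Lemma \ref{lem:multi}, with exponents
$0,m-1,m-1$, bounds the terms without $y$ by $O_m(Z_m/N_m)$. With exponents $4,m-1,m-1$, it
gives the same bound for the terms in which the frequency of the undifferentiated factor $h$
is at least a tenth of the largest one.

In the remaining terms, the other two frequencies are comparable to a single $N_i$. The
products of $y$ and $y_1$ give $O_m(N_i^{2m-5/4}w_{N_i}^2)$. In the products of $y$ with
itself, $h$ enters through $\hat h_0=0$ and $\hat h_{\pm2}=\eps$. These products give
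\[
\big(4\eps x_i^J+O_m(N_i^{-1/2})\big)N_i^{2m-1/2}w_{N_i}^2 .
\]
By \eqref{eq:peak} and $N_{i+1}\ge N_i^2$, the sum over $i\ne m$ is $O_m(Z_m/N_m)$. Hence
$\CF_m^J=x_m^J+O_m(N_m^{-1/2})$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix the $N_k$, and restrict to real parameters of norm less than $1/2$. We claim that, for
every $l$, the $C^l$ norm of a component of $\CF(X,\vartheta)-X$ tends to zero as its
index tends to infinity.

For the components indexed by $m$, this follows from Cauchy's estimates. A component
indexed by $j\in[N_k,N_{k+1})$ is holomorphic in the complex unit ball, and bounded there
by $Cj^3w_j^{-2}\le\exp(C\log^2j)$. On real points it is bounded by $j^{-0.01}$. Restrict
it to a complex line through a real point in a real direction. By the two-constants
theorem, it is $O(j^{-0.01})$ on a disk of radius $c/\log^2j$ about that point. Its
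derivatives of order $l$ are therefore $O_l(j^{-0.01}\log^{2l}j)$. This proves the claim.

Consequently $\CF$ is a smooth map into $\ell^\infty$, with $\CF(0,0)=0$. Outside a
finite set $S$ of indices, the components of $\CF-X$ have derivative of norm at most
$1/2$. By the implicit function theorem, the vanishing of the components of $\CF$ outside
$S$ determines the corresponding components of $X$ as smooth functions of
$(X_S,\vartheta)\in\R^S\times\ell^2$ near the origin.

On this neighbourhood, consider the following finitely many smooth functions:
\begin{itemize}
\item the components of $\CF$ with index in $S$;
\item $\sigma_0$, and $\mu_j$ and $\Gamma_j$ for $j<N_*$;
\item $c_n$ for $n\le2k_0+6$.
\end{itemize}
Choose a point where their joint differential has maximal rank. The rank is constant
nearby, so the level set through this point is locally a submanifold of finite
codimension. On this submanifold all components of $\CF$ are constant. So are all the
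$c_n$, by induction on $n$, and hence all the $\sigma_j^*$. It follows that $\sigma_0$ and
all the $\mu_j$ and $\Gamma_j$ are constant. The whole spectrum is therefore constant.

Pass to a further submanifold of finite codimension whose tangent space meets
$\R^S\times\{0\}$ trivially. After shrinking it, this submanifold is diffeomorphic to a ball of
$\ell^2$, and $\vartheta$ is injective on it. Since
\[
\arg\hat h_{2N_m}+\arg\hat h_{2N_m+1}=\vartheta_mN_m^{-3},
\]
distinct points give distinct functions $h$. Each of them is smooth, closed and small,
and so defines a smooth strictly convex domain.

Suppose that two of these domains are congruent. Their functions $h$ are then related by
$s\mapsto\pm s+s_0$. As $\hat h_{\pm2}=\eps$ for both, $s_0\in\{0,\pi\}$. As
$\re\hat h_n>0$ for all $n\ge n_0$, we have $s_0=0$. As $\im\hat h_n>0$ for even
$n\ge n_0$, the sign is $+$. The two functions are thus equal, which completes the proof.
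\end{proof}

\end{document}
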